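\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\LL{\mathbb L}
\def\CP{\mathbb{CP}}\def\EE{\mathbb E}\def\E{\mathcal E}\def\O{\mathcal O}
\def\An{\mathcal R}\def\HH{\mathcal H}\def\uE{\underline{\mathcal E}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Err}{Err}\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Hermitian-Yang-Mills connections, tangent cones,\\ and sharp rates of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that admissible Hermitian-Yang-Mills connections over almost Hermitian manifolds have unique tangent cones, and that the rate of convergence is either polynomial or exactly $|\log r|^{-1/2}$. For reflexive sheaves over K\"ahler manifolds we show that the algebraic tangent cone decides which case occurs.
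\end{abstract}

\tableofcontents

\section{Introduction}

Let $B$ be the unit ball in $\C^n$, $n\geq3$, and let $(J,\omega)$ be a smooth almost Hermitian structure near $\overline B$ which is standard at $0$. We assume neither that $J$ is integrable nor that $\omega$ is closed. Let $A$ be a smooth unitary connection on a rank $k$ Hermitian bundle $E$ over $B\setminus S$, where $S$ is closed and has locally finite $\HH^{2n-4}$ measure. We call $A$ \emph{admissible} if $F_A\in L^2(B)$ and the current
$$T_A=\frac1{4\pi^2}\Tr(F_A\wedge F_A)$$
is closed on $B$. We call it \emph{Hermitian-Yang-Mills} (HYM) if $F_A^{0,2}=0$ and $\Lambda_\omega F_A$ is a constant multiple of the identity. Closedness is automatic if $\HH^{2n-5}(S)=0$, because $dT_A$ is a locally flat $(2n-5)$-current supported in $S$ (\cite[4.1.20]{Fed}). So the definition covers the admissible HYM connections of Bando-Siu \cite{BS} on reflexive sheaves.

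Denote by $\lambda$ the dilation $z\mapsto\lambda z$. Following Tian \cite{Tian}, an \emph{analytic tangent cone} at $0$ consists of a limit of $\lambda_j^*A$ for some $\lambda_j\to0$, taken smoothly modulo gauge outside a closed null set, together with the weak limit of the energy measures. The measure records the blow-up cycle. Suppose that $(J,\omega)$ is K\"ahler and that $A$ lives on a reflexive sheaf $\E$. Chen and Sun \cite{CS3} attach to the stalk $\E_0$ an \emph{optimal algebraic tangent cone}. This is a torsion-free sheaf on $\CP^{n-1}$ whose Harder-Narasimhan factors $\uE^\mu$ are unique up to twists. In \cite{CS4} they prove that the analytic tangent cone is unique and is determined by the Seshadri graded sheaves of the $\uE^\mu$. Their proof rests on holomorphic sections and on moduli of sheaves. It needs integrability, and it gives no rate of convergence.

Here we remove the integrability and K\"ahler assumptions from the uniqueness theorem, and we determine the rate. Parallel transport from $z$ to $\lambda z$ identifies $\lambda^*E$ with $E$ outside a closed $\HH^{2n-2}$-null set. Let $A_\lambda$ be $\lambda^*A$ in this \emph{radial gauge}, and put
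$$\theta(r)=c_nr^{4-2n}\int_{B_r}|F_A|^2,\qquad c_n=\frac{(n-2)!}{4\pi^n},\qquad \LL=\frac1{k!}\Z .$$

\begin{thm}\label{main}
Let $A$ be an admissible HYM connection over $(B,J,\omega)$.
\begin{itemize}
\item[(I).] As $\lambda\to0$, $A_\lambda$ converges in $L^2(B)$ to a connection $A_\infty$, and the energy measures of $A_\lambda$ converge weakly. In particular the analytic tangent cone at $0$ is unique. The density $\Theta=\lim_{r\to0}\theta(r)$ lies in $\LL$.
\item[(II).] Exactly one of the following holds, for some $C,\alpha>0$ and all small $r$.

\emph{Polynomial case:}\quad $|\theta(r)-\Theta|+\|A_r-A_\infty\|_{L^2(B)}\leq Cr^\alpha$.

\emph{Logarithmic case:}\quad $C^{-1}|\log r|^{-2}\leq\theta(r)-\Theta\leq C|\log r|^{-2}$, and
$$C^{-1}|\log r|^{-1/2}\leq\inf_u\|u^*A_r-A_\infty\|_{L^2(B)}\leq\|A_r-A_\infty\|_{L^2(B)}\leq C|\log r|^{-1/2},$$
where $u$ runs over the unitary gauge transforms of class $W^{1,2}$.
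\end{itemize}
\end{thm}

\begin{thm}\label{alg}
Suppose $(J,\omega)$ is K\"ahler and $A$ is an admissible HYM connection on a reflexive sheaf $\E$. Then the polynomial case occurs if and only if every $(\uE^\mu)^{**}$ is polystable. In particular, which case occurs depends only on $\E_0$.
\end{thm}

The logarithmic case does occur (Remark \ref{example}), so the exponents $2$ and $1/2$ are optimal. It cannot occur at infinity.

\begin{thm}\label{infinity}
Let $A$ be a HYM connection on the flat $\C^n$ which is admissible on every ball and has $\sup_r\theta(r)<\infty$. Then its analytic tangent cone at infinity is unique. As $R\to\infty$, both $\theta(R)$ and $A_R$ (in $L^2(B)$) converge at the rate $O(R^{-\alpha})$ for some $\alpha>0$.
\end{thm}

These theorems allow non-isolated singularities and bubbling. The earlier rates known to us concern tangent cones which are smooth away from $0$. Yang \cite{Yang} treats Yang-Mills connections with $|F_A|\leq C|z|^{-2}$ by the method of Simon \cite{Simon}. Caniato-Parise \cite{CP} prove a log-epiperimetric inequality, which also applies in non-integrable settings, for such cones in the absence of curvature concentration. Jacob-S\'a Earp-Walpuski \cite{JSW} treat cones over direct sums of stable bundles. Uniqueness for HYM connections in the non-integrable case is raised as a problem by Caniato-Rivi\`ere \cite{CR}. They solve the analogous problem for pseudo-holomorphic maps, under an approximability assumption which plays the role of $dT_A=0$. Theorems \ref{alg} and \ref{infinity} parallel results of Zhang \cite{Zhang} and Sun-Zhang \cite{SZ} on K\"ahler-Einstein metrics with quadratic curvature bounds. Logarithmic asymptotics are also known for the HYM flow on semistable bundles \cite{HKKP,Lam}. We do not address the finer expansions found there.

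The main new ingredient is a \L ojasiewicz inequality with the optimal exponent, whose constant depends only on the energy, the rank and the dimension (Theorem \ref{loj}). The same exponent is known for the Yang-Mills functional on surfaces and for moment maps \cite{Rade,Wood}. Our proof uses no linearization. On an exact cone the holonomy around the Hopf circles is parallel, a fact used in \cite{JSW,CS1}. In general we show that it is almost parallel, and we compare the energy with Chern numbers of its approximate eigenbundles over random projective lines. The inequality comes from the integrality of these numbers.

Section \ref{s2} contains preliminaries. The inequality is proved in Section \ref{s3}, and the three theorems in Section \ref{s4}.

\medskip
\textbf{Remark on notations}: Norms and integrals are Euclidean unless a form or measure is displayed, and $\Lambda_0$ is contraction with the flat form $\omega_0$. We fix the annulus $\An=\{\frac18<|z|<\frac12\}$ and write $\|\cdot\|$ for the $L^2(\An)$ norm, normalized by $\|1\|=1$. Closed $\HH^{2n-2}$-null sets have zero capacity. They can therefore be ignored for bounded $W^{1,2}$ sections, and in Stokes' formula for $L^2$ forms with $L^1$ differential. We do so without comment.

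\section{Preliminaries}\label{s2}

\subsection{The monotonicity formula}
Let $r=|z|$, let $\xi$ generate the circle action $z\mapsto e^{2\pi is}z$, and put
$$\vartheta=\frac1{2\pi r^2}\sum(x_jdy_j-y_jdx_j),\qquad\sigma=d\vartheta,\qquad dv=d\log r\wedge\vartheta\wedge\sigma^{n-1}.$$
Then $\vartheta(\xi)=1$, the form $\sigma$ is the pull-back of the integral Fubini-Study form, and $\omega_0=\pi r^2(2\,d\log r\wedge\vartheta+\sigma)$. For an admissible $A$ write $F=F_A$, $T=T_A$, $K=\frac i{2\pi}F$ and $N=K(r\partial_r,\xi)$. We have
\begin{equation}\label{trace}
d\log r\wedge\vartheta\wedge K\wedge\sigma^{n-2}=\frac{2\pi r^2\Lambda_0K-N}{2n-2}\,dv .
\end{equation}

Fix $z_0\in B\setminus S$, and let $\Gamma$ be obtained from $T$ by the Poincar\'e homotopy operator centered at $z_0$. Its $L^1$ norm is at most $C\int|z-z_0|^{4-2n}|T|<\infty$, and mollifying $T$ shows that $d\Gamma=T$. So for almost every $r$,
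\begin{equation}\label{m}
m(r):=(\pi r^2)^{2-n}\int_{B_r}T\wedge\omega_0^{n-2}=\int_{\partial B_r}\Gamma\wedge\sigma^{n-2}.
\end{equation}
A function $W\geq0$, extended by zero to $\C^n$, satisfies the \emph{Morrey bound} with constant $C_0$ if $\int_{B_s(x)}W^2\leq C_0s^{2n-4}$ for all balls. The following is a version of Price's formula (compare \cite{Tian}).

\begin{lem}\label{mono}
If $A$ is admissible and HYM, then $|F|$ satisfies the Morrey bound near $0$, and there is a number $\Theta$ with
$$\theta(r)=m(r)+O(r)=\Theta+2c_n\int_{B_r}|z|^{4-2n}|\iota_{\partial_r}F|^2+O(r).$$
\end{lem}
\begin{proof}
Let $F^+$ be the component of $F$ orthogonal to the primitive $(1,1)$-forms of the flat structure. The HYM equation gives
\begin{equation}\label{Fplus}|F^+|\leq C(1+|z||F|).\end{equation}
By linear algebra, $\pi^{2-n}T\wedge\omega_0^{n-2}$ and $|z|^{2n-4}T\wedge\sigma^{n-2}$ have densities $c_n|F|^2$ and $2c_n|\iota_{\partial_r}F|^2$, up to errors $O(|F||F^+|)=O(|z||F|^2+|z|^{-1})$. With \eqref{m} and Stokes' formula we get, for $r/2\leq s\leq r$,
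\begin{equation}\label{dyadic}
|m(r)-\theta(r)|+\Big|m(r)-m(s)-2c_n\int_{B_r\setminus B_s}|z|^{4-2n}|\iota_{\partial_r}F|^2\Big|\leq Cr(1+\theta(r)).
\end{equation}
Hence $1+\theta(r/2)\leq(1+Cr)(1+\theta(r))$, and $\theta$ is bounded. Summing \eqref{dyadic} over dyadic scales gives the formula. After a linear change of coordinates the argument applies uniformly at nearby centers, which gives the Morrey bound.
\end{proof}

Let $I_1W=W*|z|^{1-2n}$. If $W$ satisfies the Morrey bound, then so does $(I_1W)^2$, by Adams \cite{Adams}. The Fefferman-Phong inequality \cite{Fef} says that $\int Wf^2\leq C\int|\nabla f|^2$ for every such $W$ and every compactly supported $f$. Extending functions from $\An$, we obtain
\begin{equation}\label{FP}
\int_\An\big(W+(I_1W)^2\big)f^2\leq C(n,C_0)\,\|f\|^2_{W^{1,2}(\An)} .
\end{equation}

\subsection{Slices and Chern-Simons invariants}
For a unitary connection $A$ over $S^3$, let $\cs(A)\in\R/\Z$ be the integral of $T$ for any extension of $A$ over a compact oriented $4$-manifold. This is well defined since $T$ represents $2c_2-c_1^2$. It vanishes if $A$ is pulled back by the Hopf map, as one sees by extending over the disc bundle. Also
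\begin{equation}\label{csvar}
\cs(A+b)-\cs(A)=\frac1{4\pi^2}\int\Tr\Big(b\wedge(F_A+F_{A+b})-\frac13b\wedge b\wedge b\Big).
\end{equation}
If $b(\xi)=0$, the integrand reduces to $\pm\vartheta\wedge\Tr(b\wedge\iota_\xi(F_A+F_{A+b}))$.

Let $\mathcal P\subset\mathcal P'$ be the sets of complex linear maps $g:\C^2\to\C^n$ with singular values in $[\frac14,\frac13]$ and in $(\frac18,\frac12)$ respectively. The set $\mathcal P'$ is open and connected. Write $\EE$ for the Lebesgue average over $\mathcal P$. The \emph{slice} $M_g=g(S^3)\subset\An$ is circle invariant, and we put $\Sigma_g=M_g/S^1$. Radial projection identifies $M_g\to\Sigma_g$, with its form $\vartheta$, with the standard Hopf fibration, and the bi-Lipschitz constants are uniform.

For an orthonormal basis $w,w'$ of $\C^2$, the vectors $gw,gw'$ are Euclidean coordinates on the space of all $g$. In particular $\int_{\mathcal P'}\int_{M_g}h\leq C\int_\An h$ for $h\geq0$.

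\begin{lem}\label{slices}
Let $A$ be admissible.
\begin{enumerate}
\item For almost every $g$, the slice $M_g$ misses $S$ and $\int_{M_g}\Gamma\equiv\cs(A|_{M_g})$ mod $\Z$.
\item For circle invariant $h,W\geq0$ on $\An$,
$$\EE\iint_{\Sigma_g\times\Sigma_g}\frac{h(x)W(x')}{\dist(x,x')}\leq C\int_\An h\,I_1W .$$
\item There is a probability measure $\kappa$ on $[\frac14,\frac13]$, with bounded density, such that every $L^1$ three-form $\beta$ satisfies
$$\EE\int_{M_g}\beta=\int\Big(\int_{\partial B_r}\beta\wedge\sigma^{n-2}\Big)d\kappa(r).$$
\end{enumerate}
\end{lem}
\begin{proof}
(1) The map $(g,w,s)\mapsto z_0+s(gw-z_0)$ on $\mathcal P'\times S^3\times[0,1]$ is a submersion for each $s>0$, and it misses $S$ for small $s$. By Eilenberg's inequality (\cite[2.10.25]{Fed}) and Fubini, for almost every $g$ the pull-back of $A$ to $S^3\times[0,1]$ has finite energy and is smooth outside finitely many interior points. Around each point choose spheres of radii $\epsilon\to0$ on which $\epsilon\int|F|^2\to0$. By Uhlenbeck compactness \cite{Uh} the rescaled restrictions converge weakly in $W^{1,2}$, modulo gauge, to the trivial connection. So their invariants tend to $0$, and (1) follows.

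(2) Write $x=gw$ and $x'=\cos\rho\,gw+\sin\rho\,gw'$. The area element divided by the distance is at most $C\,d\rho$ times the angular measure. For fixed $x$ and $\rho$, the point $x'$ is distributed with density at most $C\rho^{-2n}$ in $B_{C\rho}(x)$. Integrating in $\rho$ gives the kernel $C|x-x'|^{1-2n}$.

(3) Let $\kappa$ be the average of the laws of $r$ under the probability measures $\vartheta\wedge\sigma$ on $M_g$. Its density is bounded by the inequality preceding the lemma. Both sides of (3) are $U(n)$-invariant, so we may assume $\beta$ is invariant. Then $\beta=h_1(r)\vartheta\wedge\sigma+h_2(r)dr\wedge\sigma$, and both sides equal $\int h_1d\kappa$.
\end{proof}

We define $\overline m(A)=\int m\,d\kappa=\EE\int_{M_g}\Gamma$.

\subsection{Holonomy around the Hopf circles}
For $x\in\An$ outside the closed $\HH^{2n-2}$-null set $S^1\cdot S$, let $P_s$ be parallel transport along the circle from $x$ to $e^{2\pi is}x$. Write the holonomy as $P_1=e^{-2\pi i\Phi}$. The eigenvalues of $\Phi$ are defined in $\R/\Z$, so $h(\Phi)$ is a well-defined Hermitian endomorphism for each $1$-periodic function $h$. A function supported in an interval of length less than $1$ is identified with its periodization. For a circle invariant vector field $X$ we have the standard formula
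\begin{equation}\label{holvar}
P_1^{-1}\nabla_XP_1=\pm\int_0^1P_s^{-1}F(X,\xi)P_s\,ds .
\end{equation}
Let $a$ and $V$ be the root mean squares of $|\iota_\xi F|$ and of $1+|F|$ along the circles. Then
\begin{equation}\label{hol}
\nabla_\xi h(\Phi)=0,\qquad|\nabla h(\Phi)|\leq C\sup|h'|\cdot a .
\end{equation}
If $|F|$ satisfies the Morrey bound, then so does $V$, since $V^2$ is an average of rotations of $(1+|F|)^2$.

Put $\delta_0=1/(20\,k!)$. For $\mu\in\LL\cap[0,1)$ fix a smooth function $0\leq\chi_\mu\leq1$, equal to $1$ on $|x-\mu|\leq4\delta_0$ and supported in $|x-\mu|<5\delta_0$. Define
$$\psi(x)=\sum_\mu(x-\mu)\chi_\mu(x),\qquad\Psi=\psi(\Phi).$$
Thus $\Psi$ measures the deviation of the eigenvalues of $\Phi$ from $\LL$.

\section{A \L ojasiewicz inequality from the holonomy}\label{s3}

This section is devoted to the following result, in which no equation is imposed on $A$.

\begin{thm}\label{loj}
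Let $A$ be admissible, and let $|F|$ satisfy the Morrey bound on $B$ with constant $C_0$. There are $D_0,C>0$, depending only on $n,k,C_0$, such that if
$$\|\iota_\xi F\|^2+\|\Lambda_0F\|^2\leq D\leq D_0,$$
then the following hold.
\begin{enumerate}
\item $\|\Psi\|\leq CD^{1/3}$, and $\psi'(\Phi)=\Id$ outside a subset of $\An$ of volume at most $CD$.
\item $\dist\big(\overline m(A)-\|\Psi\|^2,\LL\big)\leq C\big(D+D^{1/2}\|\Psi\|\big)$.
\end{enumerate}
In particular $\dist(\overline m(A),\LL)\leq CD^{2/3}$.
\end{thm}

In Section \ref{s32} we find integrals over $M_g$ which are close to integers. A priori the integer depends on $g$, and Section \ref{s31} shows that it seldom does. We combine the two in Section \ref{s33}.

\subsection{Averages over slices}\label{s31}

\begin{prop}\label{round}
Let $\beta$ be a real three-form on $\An$ with $\beta,d\beta\in L^1$. Suppose $|\iota_\xi d\beta|\leq Wb$, where $W>0$ satisfies the Morrey bound with constant $C_0$ and $b\in L^2$. Put $e(g)=\int_{M_g}\beta$. Then
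$$\dist(\EE e,\Z)\leq C(n,C_0)\big(\EE\dist(e,\Z)+\|b\|^2\big).$$
\end{prop}
\begin{proof}
The main point is the weak type estimate
\begin{equation}\label{weak}
|\{g\in\mathcal P:|e-\EE e|>\tau\}|\leq C\tau^{-2}\|b\|^2\qquad(\tau>0).
\end{equation}
Assume this for now. We may suppose that $\EE\dist(e,\Z)+\|b\|^2$ is small. Since \eqref{weak} gives $\EE|e-\EE e|\leq C\|b\|$, there is an integer $j$ with $|\EE e-j|\leq\frac14$. Where $|e-\EE e|\leq\frac14$ we have $|e-j|=\dist(e,\Z)$. Elsewhere $|e-j|\leq2|e-\EE e|$, and by \eqref{weak} this set contributes at most $C\|b\|^2$ to $\EE|e-j|$. The proposition follows.

To prove \eqref{weak}, put $d\mu=W^2dx$ on $\An$, and for $0<s\leq1$ and $h\geq0$ define
$$\mathcal T_sh(g)=s^{1-2n}\int_{S^3}\int_{B_s(gw)}h\,d\mu\,dw .$$
We claim that
\begin{equation}\label{Lq}
\int_{\mathcal P'}(\mathcal T_sh)^q\leq Cs^{2-q}\int h^qd\mu\qquad\text{for }q=1\text{ and }q=\tfrac52 .
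\end{equation}
For $q=1$ this is Fubini. For $q=\frac52$ put $\mu_s(x)=s^{4-2n}\mu(B_s(x))$ and $H(g)=s^{-2}\int_{S^3}\mu_s(gw)dw$. H\"older's inequality gives
\begin{equation}\label{holder}(\mathcal T_sh)^{5/2}\leq(H/s)^{3/2}\,\mathcal T_s(h^{5/2}).\end{equation}
By the Morrey bound, $\mu_s\leq C$, and the mean of $\mu_s$ over a ball of radius $\rho\geq s$ is at most $C(s/\rho)^4$. Fix an orthonormal basis $w,w'$ and the vector $gw$, and let $x'=gw'$ vary in $B$. Parametrize $S^3$ by $e^{i\alpha}\cos\rho\,w+e^{i\alpha'}\sin\rho\,w'$. Minkowski's inequality gives
$$\|H\|_{L^{3/2}(dx')}\leq Cs^{-2}\int_0^{\pi/2}\min\{1,(s/\rho)^{8/3}\}\,\rho\,d\rho\leq C .$$
Now integrate \eqref{holder}. For each $w$ in the definition of $\mathcal T_s(h^{5/2})$, integrate first in $gw'$ and then in $gw$. This proves \eqref{Lq}.

Take $h=b/W$, and let $s$ run over dyadic numbers. Split $h=h1_{h>\tau s}+h1_{h\leq\tau s}$ and apply the two cases of \eqref{Lq} to the two parts. We get
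\begin{align*}
|\{\sup_s\mathcal T_sh>2\tau\}|&\leq\frac C\tau\int h\sum_{s<h/\tau}s\,d\mu+\frac C{\tau^{5/2}}\int h^{5/2}\sum_{s\geq h/\tau}s^{-1/2}d\mu\\
&\leq C\tau^{-2}\int h^2d\mu\leq C\tau^{-2}\|b\|^2 .
\end{align*}

The field $\xi$ is tangent to the slices. So Cartan's formula and mollification show that $e\in W^{1,1}_{loc}(\mathcal P')$ and $|\nabla e|(g)\leq C\int_{M_g}Wb$. Let $Q\subset\mathcal P'$ be a cube containing $g$, of diameter in $(s/2,s]$. By the Poincar\'e inequality, the mean oscillation of $e$ on $Q$ is at most $Cs|Q|^{-1}\int_Q|\nabla e|\leq C\mathcal T_sh(g)$. Hence the sharp maximal function $e^\#$ of $e$ on any cube $Q_0\subset\mathcal P'$ has $L^{2,\infty}$ norm at most $C\|b\|$. The Fefferman-Stein inequality (\cite[Chapter 5, \S7]{BSh}) states that
$$\|e-e_{Q_0}\|_{L^{2,\infty}(Q_0)}\leq C\|e^\#\|_{L^{2,\infty}(Q_0)},$$
where $e_{Q_0}$ is the mean. Covering $\mathcal P$ by a finite chain of overlapping cubes gives \eqref{weak}.
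\end{proof}

\subsection{Integrality on one slice}\label{s32}
We keep the assumptions of Theorem \ref{loj}, and may assume $D>0$. Give unordered $k$-tuples in $\R/\Z$ the $\ell^2$ matching distance. By \eqref{holvar}, the spectrum of $\Phi$ has pointwise Lipschitz constant at most $Ca$. The usual proof of the Poincar\'e inequality, by integration along segments, bounds the mean square distance between the spectra at two points of $\An$ by $CD$. So there is a tuple $(\phi_1,\dots,\phi_k)$ whose distance $f(x)$ from the spectrum of $\Phi(x)$ satisfies
\begin{equation}\label{f}|\nabla f|\leq Ca,\qquad\|f\|^2_{W^{1,2}(\An)}\leq CD .\end{equation}

Fix a slice $M=M_g$ missing $S$, and write $\Sigma=\Sigma_g$. The functions $a,V,f$ descend to continuous functions on $\Sigma$. For $0<\delta\leq\delta_0$ put
$$G(x)=\int_\Sigma\frac{V(x')}{\dist(x,x')}dx',\qquad\Err_\delta(g)=\int_\Sigma\frac{a^2}{\delta^2}+\int_{\Sigma\cap\{f\geq\delta\}}\Big(V+\frac{aG}\delta\Big).$$
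By Lemma \ref{slices}(2), \eqref{FP} and \eqref{f},
\begin{equation}\label{err}
\EE\Err_\delta\leq C\delta^{-2}\int_\An\big(a^2+Vf^2+af\,I_1V\big)\leq CD/\delta^2 .
\end{equation}

We need a gauge on the slice. Identify $M$ with $S^3$. For $y\in M$ choose a unit vector $y^\perp$ Hermitian orthogonal to $y$, and call its image in $\Sigma$ the \emph{pole}. The formula
$$s_y(\rho,\alpha)=\cos\rho\,y+e^{i\alpha}\sin\rho\,y^\perp,\qquad0\leq\rho<\pi/2,$$
defines a section of $M\to\Sigma$ away from the pole. Trivialize $s_y^*E$ by parallel transport in $\rho$.

\begin{lem}\label{gauge}
The connection form of $s_y^*A$ and the form $s_y^*\vartheta$ are both multiples of $d\alpha$. If $w_y$ is the sum of their norms, then the mean of $w_y(x)$ over $y\in M$ is at most $CG(x)$.
\end{lem}
\begin{proof}
We have $2\pi s_y^*\vartheta=\sin^2\rho\,d\alpha$. The connection form has no $d\rho$ component, and its $d\alpha$ coefficient is at most $C\int_0^\rho|F|(s_y(\rho',\alpha))\sin\rho'\,d\rho'$. After averaging over the circle through $y$, we may replace $|F|$ by $V$. Now describe the image of $y$ by polar coordinates $(\rho,\alpha')$ centered at $x$. The area element $\sin2\rho\,d\rho\,d\alpha'$ cancels the factor $|d\alpha|\leq C/\sin2\rho$. With $\tau=\rho-\rho'$ we have $\sin\rho'\leq\cos\tau$. So the mean is at most $C+C\iint V(\tau,\alpha')\cos\tau\,d\tau\,d\alpha'\leq CG(x)$.
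\end{proof}

Call a smooth function $0\leq\chi\leq1$ \emph{$\delta$-adapted} if it is supported in an interval of length less than $1$ inside $[-2,2]$, satisfies $|\chi'|\leq C/\delta$, and is identically $0$ or identically $1$ on each arc of radius $3\delta$ centered at some $\phi_j$. For such $\chi$ put
$$\beta_\chi=\vartheta\wedge\Tr\big(\chi(\Phi)K+(x\chi)(\Phi)\,\sigma\big).$$

\begin{lem}\label{degree}
If $\chi$ is $\delta$-adapted, then $\dist(\int_M\beta_\chi,\Z)\leq C\Err_\delta$.
\end{lem}
\begin{proof}
Choose $y$ such that $w=w_y$ satisfies $\int_{f\geq\delta}aw\leq C\int_{f\geq\delta}aG$. Apply Sard's theorem and the coarea formula to a mollification of $f$, at levels between $\frac32\delta$ and $\frac52\delta$. For each $\epsilon>0$ this gives a smooth domain $\Omega$ with $\{f\geq3\delta\}\subset\Omega\subset\{f\geq\delta\}$, whose boundary avoids the pole and satisfies
\begin{equation}\label{coarea}
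\int_{\partial\Omega}\Big(\frac a\delta+w\Big)\leq\frac C\delta\int_{f\geq\delta}a\Big(\frac a\delta+w\Big)+\epsilon\leq C\Err_\delta+\epsilon .
\end{equation}
The part of $M$ over $\Omega$ contributes at most $C\int_\Omega V$ to $\int_M\beta_\chi$.

Over $\Sigma\setminus\Omega$ the endomorphism $\Pi=\chi(\Phi)$ is a projection. Give the determinant line of its image the induced connection, plus $-2\pi ih\vartheta$ with $h=\Tr(x\chi)(\Phi)$. This connection has trivial holonomy on the circles. Its Chern form is
$$c=\Tr(\Pi K)+\tfrac i{2\pi}\Tr(\Pi\nabla\Pi\wedge\nabla\Pi)+h\sigma+dh\wedge\vartheta .$$
By \eqref{hol} we have $\vartheta\wedge c=\beta_\chi+O(a^2/\delta^2)$ and $|\iota_\xi c|\leq C(|\iota_\xi F|+a/\delta)$. Parallel transport lifts the circle action to the line bundle. Averaging the connection under this action changes it by $O(a/\delta)$, and does not change $\int\vartheta\wedge c$. The averaged connection descends to $\Sigma\setminus\Omega$. Hence $\dist(\int\vartheta\wedge c,\Z)$ is bounded by the sum of its holonomy angles along the components of $\partial\Omega$.

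Compute these angles using $s_y$ and the trivialization of $s_y^*E$. Then $\Pi$ maps $\partial\Omega$ to a fixed Grassmannian with speed $O(a/\delta+w)$. The connection differs from the pull-back of the tautological one by $O(a/\delta+w)$. The tautological holonomy angle of a loop is at most a constant times its length. So \eqref{coarea} finishes the proof.
\end{proof}

\begin{lem}\label{CS}
Suppose every $\phi_j$ is within $\delta_0$ of $\LL$, and put $\widehat\Phi=\sum_\mu(x\chi_\mu)(\Phi)$. Then
$$\dist\Big(\cs(A|_M)-\int_M\vartheta\wedge\Tr(2\widehat\Phi K+\widehat\Phi^2\sigma),\ \Z\Big)\leq C\Err_{\delta_0}.$$
\end{lem}
\begin{proof}
Let $A'=A-2\pi i\widehat\Phi\vartheta$. By \eqref{csvar}, the quantity to be estimated is $\cs(A')$. By \eqref{hol}, $|\iota_\xi F_{A'}|\leq C(|\iota_\xi F|+a)$. Moreover $A'$ has trivial holonomy on the circles outside $\Omega=\{f\geq\delta_0\}$. Since $V\geq1$, we may assume that $\Omega$ has less than half the area of $\Sigma$. By Lemma \ref{gauge} we can then choose $y$ with the pole outside $\Omega$ and $\int_\Omega aw\leq C\int_\Omega aG$, where $w=w_y$.

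Use $s_y$ and $A'$-parallel transport along the circles. Away from the pole, $A'$ becomes a path $b_s$, $0\leq s\leq1$, of connections on $E'=s_y^*E$, whose speed is bounded by $C|\iota_\xi F_{A'}|$. The ends are glued by a unitary automorphism $U$ with $b_1=U^*b_0$, and $U=\Id$ outside $\Omega$. Put $\bar b=\int_0^1b_sds$. Then
\begin{equation}\label{path}|b_s-\bar b|+|\nabla_{\bar b}U|\leq Ca .\end{equation}
Outside $\Omega$ the bundle $E$ descends to $\Sigma$, and $\bar b$ is the descent of the circle average of $A'$. So $E'$ and $\bar b$ extend smoothly over the pole.

Fix a smooth function $\eta(s)$, equal to $0$ near $0$ and to $1$ near $1$. For any connection $b$ on $E'\to\Sigma$, the path $b+\eta(s)U^{-1}\nabla_bU$ defines a smooth connection $A(b,U)$ on $E|_M$. Outside $\Omega$ it is the pull-back of $b$. The contraction of its curvature with $\xi$ is $\eta'U^{-1}\nabla_bU$. Choose $b^\flat$ equal to the product connection of our trivialization outside a small disc around the pole, disjoint from $\Omega$. The connections $A'$, $A(\bar b,U)$ and $A(b^\flat,U)$ differ by forms which vanish on $\xi$.

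By \eqref{csvar} and \eqref{path}, the invariants of $A'$ and $A(\bar b,U)$ differ by at most $C\int_\Sigma a^2$. For $A(\bar b,U)$ and $A(b^\flat,U)$, the integrand in \eqref{csvar} is supported over $\Omega$. It is a sum of wedge products of two of the forms $\bar b-b^\flat$ and $dU$, with bounded coefficients. By Lemma \ref{gauge} and \eqref{path}, each of these forms is $O(a)$ plus a multiple of $d\alpha$ of size $O(w)$. As $d\alpha\wedge d\alpha=0$, the invariants differ by at most $C\int_\Omega(a^2+aw)\leq C\Err_{\delta_0}$. For the same reason, the map $U:\Sigma\to U(k)$ has area at most $C\Err_{\delta_0}$.

It remains to estimate $\cs(A(b^\flat,U))$. Outside the small disc, this connection is pulled back from the connection $d+\eta(s)u^{-1}du$ over $U(k)\times S^1$. Integrating the form $T$ of the latter over $S^1$ gives a closed three-form $\tau$ on $U(k)$ with integer periods. Since $\pi_2(U(k))=0$, we can contract $U$ to $\Id$ relative to the disc. Since $\cs(A(b^\flat,\Id))=0$, it follows that $\pm\cs(A(b^\flat,U))$ is the integral of $\tau$ over this homotopy. Modulo $\Z$, we may replace the homotopy by any integral current bounding $U_*[\Sigma]$. We may assume that the area of $U$ is small. Then the isoperimetric inequality (\cite[4.4.2]{Fed}) provides such a current of mass at most $C\Err_{\delta_0}$.
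\end{proof}

\subsection{Proof of the inequality}\label{s33}
\begin{proof}[Proof of Theorem \ref{loj}]
For a periodic function $h$ put
$$P(h)=\EE\int_{M_g}\vartheta\wedge\Tr(h(\Phi)K),\qquad Q(h)=\EE\int_{M_g}\Tr h(\Phi)\,\vartheta\wedge\sigma .$$
By Lemma \ref{slices}(3), $Q(h)=\int\Tr h(\Phi)\,d\nu$ for a probability measure $\nu$ on $\An$ with bounded density. The same lemma and \eqref{trace} give
\begin{equation}\label{P}|P(h)|\leq CD^{1/2}\|h(\Phi)\| .\end{equation}
If $\chi$ is $\delta$-adapted, the Bianchi identity and \eqref{hol} give
$$|\iota_\xi d\beta_\chi|\leq C(1+|F|)(|\iota_\xi F|+a/\delta).$$
So Proposition \ref{round}, Lemma \ref{degree} and \eqref{err} yield
\begin{equation}\label{avdeg}\dist\big(P(\chi)+Q(x\chi),\Z\big)\leq CD/\delta^2 .\end{equation}

Take $\delta=D^{1/3}$, and consider the union of the arcs of radius $5\delta$ centered at the $\phi_j$. Let $I$ be one of its components, lifted to $[-2,2]$. It has length at most $10k\delta$, and contains some number $l\geq1$ of the $\phi_j$. Choose a $\delta$-adapted $\chi$ supported in $I$ and equal to $1$ at these points. By \eqref{f}, $\nu(f>\delta)\leq CD/\delta^2=C\delta$. Hence $Q(x\chi)=l\phi_j+O(\delta)$ for each $\phi_j\in I$. By \eqref{P} and \eqref{avdeg}, $l\phi_j$ is within $C\delta$ of an integer. Thus
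$$\dist(\phi_j,\LL)\leq CD^{1/3}\qquad\text{for all }j .$$
With \eqref{f} this gives $\|\Psi\|\leq CD^{1/3}$. If $D_0$ is small, it also shows that $\psi'(\Phi)=\Id$ on $\{f<\delta_0\}$. The complement of this set has volume at most $CD$, so (1) is proved.

The functions $\chi_\mu$ are now $\delta_0$-adapted. Let $k_\mu$ be the number of the $\phi_j$ near $\mu$. The number $P(\chi_\mu)+Q(x\chi_\mu)$ is within $CD$ of an integer by \eqref{avdeg}, and within $CD^{1/3}$ of $k_\mu\mu\in\LL$. Therefore
\begin{equation}\label{kmu}
k_\mu\mu\in\Z,\qquad P(\chi_\mu)+Q(x\chi_\mu)=k_\mu\mu+O(D),\qquad Q(\chi_\mu)=k_\mu+O(D).
\end{equation}

Apply Proposition \ref{round} to $\beta=\Gamma-\vartheta\wedge\Tr(2\widehat\Phi K+\widehat\Phi^2\sigma)$. Since $|\iota_\xi T|\leq C|F||\iota_\xi F|$, we can take $W=1+|F|$ and $b=C(|\iota_\xi F|+a)$. By Lemma \ref{slices}(1), Lemma \ref{CS} and \eqref{err}, $\EE\int_{M_g}\beta$ is within $CD$ of an integer. We have $\widehat\Phi=\Psi+\sum\mu\chi_\mu(\Phi)$ everywhere, and
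$$\widehat\Phi^2=\Psi^2+\sum_\mu\big(2\mu\,x\chi_\mu-\mu^2\chi_\mu\big)(\Phi)\qquad\text{on }\{f<\delta_0\}.$$
Using \eqref{kmu} we conclude that
$$\overline m(A)\equiv\sum_\mu k_\mu\mu^2+2P(\psi)+Q(\psi^2)+O(D)\mod\Z .$$
The sum lies in $\LL$ by \eqref{kmu}, and $|P(\psi)|\leq CD^{1/2}\|\Psi\|$. Finally, the Poincar\'e inequality shows that the function $|\Psi|$ is within $CD^{1/2}$ of the constant $\|\Psi\|$ in $L^2$. So $Q(\psi^2)=\|\Psi\|^2+O(D+D^{1/2}\|\Psi\|)$. This proves (2).
\end{proof}

\section{Proof of the main theorems}\label{s4}

\subsection{Uniqueness and upper bounds}\label{s41}
Let $A$ be as in Theorem \ref{main}. After a fixed dilation we may assume that the Morrey bound holds on $B$. Write $A^t=A_{e^{-t}}$. Let $F^t,\Psi^t,\nabla^t$ be the associated objects, all viewed on $E$ through the radial gauge. Define
$$Y(t)=2c_n\int_{B_{e^{-t}}}|z|^{4-2n}|\iota_{\partial_r}F|^2+e^{-t},\qquad y=Y^{1/2},\qquad D(t)=Y(t)-Y(t+3).$$
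Then $Y$ decreases to $0$, and $\frac12e^{-t}\leq D(t)\leq Y(t)$. Lemma \ref{mono} and \eqref{Fplus} give
\begin{gather*}
\theta(e^{-t})=\Theta+Y(t)+O(e^{-t}),\qquad\overline m(A^t)=\Theta+Y(t)+O(D(t)),\\
\|\iota_{\partial_r}F^t\|^2+\|\iota_\xi F^t\|^2\leq CD(t),\qquad\|\Lambda_0F^t\|\leq Ce^{-t}.
\end{gather*}
Apply Theorem \ref{loj} to $A^t$. Letting $t\to\infty$ shows that $\Theta\in\LL$. For large $t$ the nearest point of $\LL$ in that theorem must then be $\Theta$, so
\begin{equation}\label{YD}
Y\leq CD^{2/3},\qquad\big|\,y-\|\Psi^t\|\,\big|\leq CD^{1/2}.
\end{equation}

We now argue in the usual way, as in \cite{Simon}. The first inequality in \eqref{YD} and the mean value theorem give
\begin{equation}\label{step}
y(t+3)^{-1}-y(t)^{-1}\geq c,\qquad y(t)^{1/2}-y(t+3)^{1/2}\geq cD(t)^{1/2}
\end{equation}
for some $c>0$. Hence $y\leq C/t$ and $\int_t^\infty D^{1/2}\leq Cy(t)^{1/2}$. In the radial gauge we have $\partial_tA^t=-\iota_{r\partial_r}F^t$. Splitting $B$ into annuli bounds the $L^2(B)$ norm of this form by $C\sum_{j\geq0}e^{-j}D(t+j)^{1/2}$. Thus $A^t$ has a limit $A_\infty$, and
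\begin{equation}\label{conv}\|A^t-A_\infty\|_{L^2(B)}\leq Cy(t)^{1/2}\leq Ct^{-1/2}.\end{equation}

Similarly $\partial_tT_{A^t}=-d(\iota_{r\partial_r}T_{A^t})$, and the $L^1(B)$ norm of $\iota_{r\partial_r}T_{A^t}$ is integrable in $t$. So $T_{A^t}$ converges as a current. Wedging with $\omega_0^{n-2}$ and using \eqref{Fplus}, we see that the energy measures converge.

Finally, suppose that isomorphisms $u_j$ carry $A^{t_j}$ to connections which converge smoothly to some $A'$ outside a closed null set. By \eqref{conv}, the $u_j$ are locally bounded in $W^{1,2}$ outside this set and $S$. A weak limit $u$ is unitary and satisfies $u^*A'=A_\infty$. So any two such limits $A'$ are related by a parallel isomorphism, which is smooth wherever both are smooth. This proves Part (I) of Theorem \ref{main}, and the logarithmic upper bounds.

\subsection{The lower bounds}
If $\liminf_{t\to\infty}D/Y>0$, then $Y$ decays exponentially, and by \eqref{conv} we are in the polynomial case. In this subsection we assume
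\begin{equation}\label{slow}\liminf_{t\to\infty}D(t)/Y(t)=0\end{equation}
and prove that we are in the logarithmic case. All sections are taken over $\An$, and \emph{parallel} means bounded and parallel for $A_\infty$. Inner products of parallel sections are constant.

\begin{lem}\label{compact}
If $t_j\to\infty$ and $D(t_j)/Y(t_j)\to0$, then a subsequence of $\Psi^{t_j}/y(t_j)$ converges in $L^2$ to a parallel Hermitian endomorphism $\Pi$ with $|\Pi|=1$.
\end{lem}
\begin{proof}
Put $u_j=\Psi^{t_j}/y(t_j)$. By \eqref{hol} and \eqref{YD}, $\|\nabla^{t_j}u_j\|\to0$ and $\|u_j\|\to1$. So $|u_j|\to1$ in $L^2$, and we may replace $u_j$ by $u_j/\max\{1,|u_j|\}$. Now \eqref{conv} gives $\|\nabla_{A_\infty}u_j\|\to0$, and shows that $u_j$ is bounded in $W^{1,2}_{loc}(\An\setminus S)$. Rellich's theorem and bounded convergence finish the proof.
\end{proof}

The next lemma is an approximate conservation law. Fix a smooth function $\eta(\log r)$ with compact support in $\An$ and $\int\eta\,dv=1$. Put $\zeta=\eta-\eta'/(2n-2)$, so that $\int\zeta\,dv=1$. For a bounded Hermitian endomorphism $\Pi$ of class $W^{1,2}$, define
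$$X_\Pi(t)=\int\zeta\Tr(\Pi\Psi^t)\,dv .$$

\begin{lem}\label{conserve}
For large $t$, $|X_\Pi'(t)|\leq C\big(D(t)^{1/2}\|\nabla^t\Pi\|+D(t)\sup|\Pi|\big)$.
\end{lem}
\begin{proof}
Drop the index $t$, and write $\approx$ for equality up to the stated error. We have $X_\Pi'=-\int\zeta\Tr(\Pi\nabla_{r\partial_r}\Psi)dv$. Put $\overline N=\int_0^1P_s^{-1}NP_sds$, and work in an eigenbasis of $\Phi$, with eigenvalues $x_p$. By \eqref{holvar}, the matrix of $\nabla_{r\partial_r}\Psi$ is $\pm c(x_p,x_q)\overline N_{pq}$. Here the divided difference $c$ is smooth on the torus and equals $\psi'$ on the diagonal. Where $\psi'(\Phi)=\Id$, it follows that
$$|\Tr(\Pi\nabla_{r\partial_r}\Psi)\mp\Tr(\Pi\overline N)|\leq Ca\,|[P_1,\Pi]| .$$
The remaining set has volume at most $CD$, so it contributes at most $CD\sup|\Pi|$. Both $[P_1,\Pi]$ and $P_s^{-1}\Pi P_s-\Pi$ have $L^2$ norm at most $\|\nabla_\xi\Pi\|$. Since $\zeta\,dv$ is circle invariant, we obtain
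$$\mp X_\Pi'\approx\int\zeta\Tr(\Pi\overline N)dv\approx\int\zeta\Tr(\Pi N)dv .$$
Now apply Stokes' formula to $\eta\Tr(\Pi K)\wedge\vartheta\wedge\sigma^{n-2}$. By \eqref{trace}, the Bianchi identity and $\|\Lambda_0F\|\leq CD$,
$$\int\zeta\Tr(\Pi N)dv\approx-\int\eta\Tr(\nabla\Pi\wedge K)\wedge\vartheta\wedge\sigma^{n-2}.$$
The right side is $\approx0$, because \eqref{trace} gives $|K\wedge\vartheta\wedge\sigma^{n-2}|\leq C(|\iota_{\partial_r}F|+|\Lambda_0F|)$.
\end{proof}

\begin{prop}\label{lowerY}
Under \eqref{slow} we have $y(t)\geq c/t$ for some $c>0$ and all large $t$.
\end{prop}
\begin{proof}
Call $t$ \emph{slow} if $D(t)\leq\epsilon Y(t)$. By Lemma \ref{compact} we can fix $\epsilon>0$ such that every large slow $t$ admits a parallel $\Pi$ with $|\Pi|=1$ and $X_\Pi(t)\geq y(t)/2$. Write $y=y(t)$. For $s\geq t$, \eqref{conv} gives $\|\nabla^s\Pi\|\leq Cy^{1/2}$. Also $\int_t^\infty D\leq3y^2$. So Lemma \ref{conserve} and Cauchy-Schwarz give
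$$|X_\Pi(s)-X_\Pi(t)|\leq C\big((s-t)^{1/2}y^{3/2}+y^2\big).$$
By \eqref{YD}, $|X_\Pi(s)|\leq Cy(s)$. Hence there are $c_1,c_2>0$, independent of $t$, such that
\begin{equation}\label{persist}y(s)\geq c_1y(t)\qquad\text{for }t\leq s\leq t+2c_2/y(t).\end{equation}
The second half of this interval contains a point $t^+$ with $D(t^+)\leq3y^3/c_2$. For large $t$, \eqref{persist} shows that $t^+$ is again slow, and that $t^+y(t^+)\geq c_1c_2$. Start from one large slow time and iterate $t\mapsto t^+$. We get times $t_j\to\infty$ with $y(t_j)\geq c_1c_2/t_j$, and \eqref{persist} covers the intervals between them.
\end{proof}

\begin{prop}\label{lowerA}
Under \eqref{slow}, there are no $t_j\to\infty$ and uniformly bounded homomorphisms $u_j:(E,A_\infty)\to(E,A^{t_j})$ of class $W^{1,2}$ over $\An$ with
$$\|\nabla u_j\|=o(t_j^{-1/2}),\qquad\inf_j\int_\An|\det u_j|>0 .$$
\end{prop}
\begin{proof}
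Suppose they exist. We pass to subsequences freely. As in Lemma \ref{compact}, $u_j$ converges in $L^2$ to a parallel $u$, which is invertible. Recall that $y(t)$ is comparable to $1/t$ and that $\int_t^\infty D\leq Ct^{-2}$. So we can choose $t_j'\in[t_j,t_j+t_j^{1/2}]$ with $D(t_j')=o(t_j^{-2})$. Let $\Pi'$ be the limit given by Lemma \ref{compact} along $t_j'$, and put
$$\Pi_j=(u_ju^{-1})\Pi'(u_ju^{-1})^* .$$
These sections are uniformly bounded and converge to $\Pi'$ in $L^2$. Since $\int_{t_j}^{t_j'}D^{1/2}\leq Ct_j^{-3/4}$, they satisfy $\|\nabla^{t_j'}\Pi_j\|=o(t_j^{-1/2})$.

Let $\epsilon>0$ be small. The constants $C$ below do not depend on it. Choose $t_j''\in[(1+\epsilon)t_j,(1+2\epsilon)t_j]$ with $D(t_j'')=o(t_j^{-2})$, and let $\Pi''$ be the corresponding limit. Put
$$\gamma_j=y(t_j')-y(t_j''),\qquad\ell_j=\int_{t_j'}^{t_j''}D^{1/2}=O(t_j^{-1/2}).$$
As $\Tr(\Pi'\Pi'')$ is a constant at most $1$, we have $X_{\Pi_j}(t_j')-X_{\Pi_j}(t_j'')\geq\gamma_j-o(t_j^{-1})$. For $s\in[t_j',t_j'']$ we have $\|\nabla^s\Pi_j\|\leq C\ell_j+o(t_j^{-1/2})$. So Lemma \ref{conserve} gives $\gamma_j\leq C\ell_j^2+o(t_j^{-1})$. On the other hand,
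$$\ell_j^2\leq2\epsilon t_j\int_{t_j'}^{t_j''}D\leq6\epsilon t_j\big(Y(t_j')-Y(t_j'')+D(t_j'')\big)\leq C\epsilon\gamma_j+o(t_j^{-1}).$$
For small $\epsilon$ we conclude that $\gamma_j=o(t_j^{-1})$. But \eqref{step} and Proposition \ref{lowerY} give $\gamma_j\geq c\,\epsilon/t_j$, a contradiction.
\end{proof}

For unitary $u$ we have $|\nabla u|=|u^*A^t-A_\infty|$. So Propositions \ref{lowerY} and \ref{lowerA} give the two lower bounds, and Theorem \ref{main} is proved.

\subsection{The algebraic criterion}
Now let $A$ be as in Theorem \ref{alg}, in holomorphic coordinates. We use the following results of Chen and Sun. Here $Gr^{HNS}$ denotes the graded sheaf of a Harder-Narasimhan-Seshadri filtration, and a holomorphic section $s$ of a cone is homogeneous of degree $d$ if $\nabla_{r\partial_r}s=d\cdot s$.

\begin{thm}[{\cite[Sections 3 and 4.1]{CS4}}]\label{CSthm}\
\begin{enumerate}
\item For a nonzero holomorphic section $s$ of $\E$, the degree
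$$d(s)=\lim_{r\to0}\frac{\log\int_{B_r}|s|^2}{2\log r}-n$$
exists and lies in $\LL$.
\item The $\C[z]$-module $\gr\E=\bigoplus_d\{d(s)\geq d\}/\{d(s)>d\}$ is finitely generated and torsion-free. Each nonzero part with $d\in\mu+\Z$, graded by $d-\mu$, defines a semistable sheaf $\uE^\mu$ of slope $\mu$. Up to twists, these are the Harder-Narasimhan factors of an optimal algebraic tangent cone.
\item $A_\infty$ is the HYM cone on the reflexive sheaf $\E_\infty$ over $\C^n$ induced by $\bigoplus\uE^\mu_\infty$, where $\uE^\mu_\infty=(Gr^{HNS}\uE^\mu)^{**}$. Its homogeneous sections of degree $\mu+j$ form $H^0(\uE^\mu_\infty(j))$.
\item There is a sequence $\lambda_j\to0$ such that $\E_\infty$ is generically generated by homogeneous sections which are limits of sequences $\lambda_j^*s_j$, bounded in $L^2(B)$, with $d(s_j)$ equal to the degree of the limit.
\end{enumerate}
\end{thm}

Holomorphic sections are locally bounded and of class $W^{1,2}$, and they obey the mean value inequality (\cite{BS}, \cite[Section 2.1]{CS4}). Hence, near $0$,
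\begin{equation}\label{pointwise}|s|\leq C_\epsilon|z|^{d(s)-\epsilon}\qquad\text{for every }\epsilon>0 .\end{equation}
Theorem \ref{alg} follows from the next two propositions.

\begin{prop}
In the polynomial case every $(\uE^\mu)^{**}$ is polystable.
\end{prop}
\begin{proof}
Choose $0<\epsilon<1/k!$ with $\|A^t-A_\infty\|\leq Ce^{-2\epsilon t}$. Let $s$ have degree $d$, and let $s^t$ be its pull-back to $\An$ in the radial gauge. Let $L$ be the $A_\infty$-derivative along $\xi$, divided by $2\pi i$. It is self-adjoint on $L^2(\An)$, with spectrum in $\LL$. The Cauchy-Riemann equation along complex lines through $0$ and \eqref{pointwise} give
$$\|\partial_ts^t+Ls^t\|\leq C\|A^t-A_\infty\|\sup|s^t|\leq Ce^{-(d+\epsilon)t}.$$
Integrate this equation forward on the spectral subspace $L>d$. Integrate it backward from $t=\infty$ on the subspace $L<d$, which \eqref{pointwise} permits. Both components of $s^t$ are $O(e^{-(d+\epsilon)t})$. Integrating the remaining component, we find
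$$\|e^{dt}s^t-\bar s\|\leq Ce^{-\epsilon t},\qquad L\bar s=d\cdot\bar s .$$
The limit $\bar s$ is holomorphic, hence homogeneous of degree $d$. It is nonzero, since otherwise $d(s)\geq d+\epsilon$.

The map $s\mapsto\bar s$ therefore embeds $\gr\E$, as a graded module, into the homogeneous sections of $\E_\infty$. It induces injections $\uE^\mu\to\uE^\mu_\infty$ between sheaves of equal rank and slope. These are isomorphisms outside codimension two. So $(\uE^\mu)^{**}\simeq\uE^\mu_\infty$, which is polystable.
\end{proof}

\begin{prop}
If every $(\uE^\mu)^{**}$ is polystable, then the polynomial case occurs.
\end{prop}
\begin{proof}
We construct homomorphisms of the kind excluded by Proposition \ref{lowerA}. This shows that \eqref{slow} fails.

\medskip\noindent\textbf{Generators.}
By assumption $\uE^\mu_\infty\simeq(\uE^\mu)^{**}$. So $\gr\E$ embeds into the homogeneous sections of $\E_\infty$. Choose sections $s_l$ of $\E$, of degrees $d_l$, whose classes $\bar s_l$ generate $\gr\E$. Outside an algebraic cone $Z$ of codimension at least two, $\E_\infty$ is locally free and generated by the $\bar s_l$.

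We can arrange that $s_1\wedge\dots\wedge s_k$, a holomorphic section of the smooth Hermitian line bundle $\det\E$, vanishes at $0$ to order exactly $d'=d_1+\dots+d_k$. Indeed, take $k$ sequences as in Theorem \ref{CSthm}(4) with generically independent limits. Their wedge products are locally bounded holomorphic functions. They subconverge to a nonzero homogeneous polynomial whose degree is the sum of the $k$ degrees. So for some $j$ the wedge product vanishes at most to that order, and by \eqref{pointwise} exactly to that order. We include these $k$ sections among the $s_l$.

\medskip\noindent\textbf{An almost holomorphic homomorphism.}
The map $(\tau_l)\mapsto\sum\bar s_l\otimes\tau_l$, from tuples of sections of $\E_\infty^*$ to endomorphisms of $\E_\infty$, is onto outside $Z$. Hence there are homogeneous polynomials $q_\alpha$, of one degree $d$ and without common zeros outside $Z$, such that
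$$q_\alpha\Id=\sum_l\bar s_l\otimes\tau_{\alpha l},$$
where $\tau_{\alpha l}$ is homogeneous of degree $d-d_l$. Define homomorphisms from $\E_\infty$ to $\E$ by
$$\varphi_\alpha=\sum_ls_l\otimes\tau_{\alpha l},\qquad\varphi=\sum_\alpha\frac{\bar q_\alpha\varphi_\alpha}{|q|^2}.$$
The section $\varphi_\alpha(\bar s_l)-q_\alpha s_l$ has zero class in degree $d+d_l$ of $\gr\E$. By \eqref{pointwise} it is $O(|z|^{d+d_l+\epsilon})$ for some $\epsilon>0$. Therefore
$$q_\beta\varphi_\alpha-q_\alpha\varphi_\beta=\sum_l(\varphi_\alpha(\bar s_l)-q_\alpha s_l)\otimes\tau_{\beta l}=O(|z|^{2d+\epsilon}).$$
Note also that $\bar\partial\varphi=\sum\bar\partial(\bar q_\alpha/|q|^2)(\varphi_\alpha-q_\alpha\varphi)$. Put $\varrho=\dist(z,Z)/|z|$. The classical \L ojasiewicz inequality bounds $|q|/|z|^d$ from below by a power of $\varrho$. So for some $p$,
$$|\varphi|\leq C|z|^{-1}\varrho^{-p},\qquad|\bar\partial\varphi|\leq C|z|^{\epsilon-1}\varrho^{-p},\qquad|\varphi(\bar s_l)-s_l|\leq C|z|^{d_l+\epsilon}\varrho^{-p}.$$
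Choose an open cone on which $\varrho$ and $|z|^{-d'}|s_1\wedge\dots\wedge s_k|$ are bounded below near $0$. The last estimate and \eqref{pointwise} give $|\det\varphi|\geq c>0$ on this cone near $0$.

\medskip\noindent\textbf{An energy estimate.}
Let $h=\frac12\log(1+|\varphi|^2)$, and consider the unit section $\mathbf e=e^{-h}(1,\varphi)$ of $\O\oplus\mathcal Hom(\E_\infty,\E)$. Let $\nabla^\perp\mathbf e$ be the part of $\nabla\mathbf e$ orthogonal to $\C\mathbf e$, and put $\gamma=\operatorname{Im}\langle\nabla\mathbf e,\mathbf e\rangle$. For a unit vector $X$, direct computation gives
\begin{gather*}
\gamma(JX)=Xh+O(|\bar\partial\varphi|),\qquad\nabla^\perp_{JX}\mathbf e=i\nabla_X^\perp\mathbf e+O(|\bar\partial\varphi|),\\
d\gamma(X,JX)=\operatorname{Im}\langle F(X,JX)\mathbf e,\mathbf e\rangle+2\operatorname{Im}\langle\nabla^\perp_{JX}\mathbf e,\nabla^\perp_X\mathbf e\rangle .
\end{gather*}
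Take the trace and use $\Lambda_0F_{A_\infty}=0$. We obtain a vector field $W=O(|\bar\partial\varphi|)$ such that, weakly outside $Z$,
$$\operatorname{div}(\nabla h+W)\geq\tfrac12|\nabla^\perp\mathbf e|^2-C|\bar\partial\varphi|^2-C|\Lambda_0F_A| .$$

Let $\epsilon'=\epsilon/(2p)$. Choose a cut-off function $\chi$, equal to $0$ where $\varrho\leq|z|^{\epsilon'}$ and to $1$ where $\varrho\geq C|z|^{\epsilon'}$, with $|\nabla^j\chi|\leq C|z|^{-j-j\epsilon'}$ for $j=1,2$. In a dyadic annulus of radius $r$, the set $\{\chi\neq1\}$ has relative volume $O(r^{4\epsilon'})$. On the support of $\chi$ we have $h\leq C|\log r|$ and $r|\bar\partial\varphi|\leq Cr^{\epsilon/2}$. Multiplying by $\chi$, we get
$$\operatorname{div}(\nabla(\chi h)+W')\geq\tfrac12\chi|\nabla^\perp\mathbf e|^2-R,\qquad W'=\chi W-2h\nabla\chi,$$
where the means of $r|W'|$ and $r^2|R|$ over dyadic annuli are $O(r^{\epsilon''})$ for some $\epsilon''>0$.

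Take the means of $\chi h$ and of $\frac12r^2\chi|\nabla^\perp\mathbf e|^2$ over the sphere $r=e^{-t}$. Convolve them in $t$ with a nonnegative bump function which is positive on $[-3,3]$, and call the results $H(t)$ and $I(t)$. Then $H\geq0$, $H+|H'|\leq Ct$, and
$$H''-(2n-2)H'\geq I-Ce^{-\epsilon''t}.$$
Multiplying by $e^{-(2n-2)t}$ and integrating to infinity gives
$$-H'(t)\geq\int_t^\infty e^{-(2n-2)(s-t)}I(s)\,ds-Ce^{-\epsilon''t}.$$
So $H$ is bounded and $\int^\infty I<\infty$.

Finally put $u=\chi\varphi/(1+|\varphi|^2)$. This is $\chi$ times a block of the projection onto $\C\mathbf e$, so $|u|\leq1$ and $|\nabla u|^2\leq C(\chi|\nabla^\perp\mathbf e|^2+|\nabla\chi|^2)$. As the cone is dilation invariant, pulling back $u$ gives homomorphisms $u^t:(E,A_\infty)\to(E,A^t)$ over $\An$ with $\int^\infty\|\nabla u^t\|^2dt<\infty$. Thus $\|\nabla u^{t_j}\|=o(t_j^{-1/2})$ for some $t_j\to\infty$. On the open cone chosen above, $|\det u|\geq ce^{-2kh}$ near $0$. Since $H$ is bounded, Jensen's inequality bounds $\int_\An|\det u^t|$ from below. These are the required homomorphisms.
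\end{proof}

\begin{rmk}\label{example}
Here is an instance of the logarithmic case, of the kind used in \cite{CS2} to exhibit bubbling. Let $\mathcal F$ be the cokernel of
$$(z_0z_1+z_1^2,\ z_0z_2+z_2^2,\ z_3^2):\O(-2)\to\O^{\oplus3}$$
on $\CP^3$. It is reflexive of rank two, with $c_1=2$ and $H^0(\mathcal F(-1))=0$. So it is stable, and it carries an admissible HYM connection by \cite{BS}. Its germ at $[1:0:0:0]$ is the cone over the bundle $\uE$ on $\CP^2$ given by the cokernel of
$$(z_1,z_2,z_3^2):\O(-2)\to\O(-1)^{\oplus2}\oplus\O .$$
We have $c_1(\uE)=0$, $h^0(\uE(-1))=0$ and $h^0(\uE)=1$. Hence $\uE$ is semistable, and so is an optimal algebraic tangent cone, but it is not polystable.
\end{rmk}

\subsection{Tangent cones at infinity}
\begin{proof}[Proof of Theorem \ref{infinity}]
The energy bound forces $\Lambda_0F=0$. So \eqref{dyadic} holds with no error, at every center. Thus $m=\theta$ increases to a limit $\Theta_\infty$, and $|F|$ satisfies the Morrey bound on $\C^n$. Put $Y(R)=\Theta_\infty-\theta(R)$. For large $R$, Theorem \ref{loj} applies to $A_R$ with $D=C(Y(R/8)-Y(R))$. It shows that $\Theta_\infty\in\LL$ and that
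$$-Y(R)\geq\overline m(A_R)-\Theta_\infty\geq\|\Psi\|^2-C(D+D^{1/2}\|\Psi\|)\geq-CD .$$
Hence $Y(R)\leq C(Y(R/8)-Y(R))$, and $Y$ decays polynomially. Splitting $B$ into annuli shows that $\|\iota_{r\partial_r}F_{A_R}\|_{L^2(B)}$ also decays polynomially. Convergence of $A_R$ and of the energy measures now follows as in Section \ref{s41}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Adams} D. R. Adams, \emph{A note on Riesz potentials}, Duke Math. J. 42 (1975).
\bibitem{BS} S. Bando, Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.
\bibitem{BSh} C. Bennett, R. Sharpley, \emph{Interpolation of Operators}, Academic Press, 1988.
\bibitem{CP} R. Caniato, D. Parise, \emph{Almost minimizing Yang-Mills fields: log-epiperimetric inequality, non-concentration, and uniqueness of tangents}, arXiv:2410.15540.
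\bibitem{CR} R. Caniato, T. Rivi\`ere, \emph{The unique tangent cone property for weakly holomorphic maps into projective algebraic varieties}, arXiv:2108.10371.
\bibitem{CS1} X. Chen, S. Sun, \emph{Singularities of Hermitian-Yang-Mills connections and Harder-Narasimhan-Seshadri filtrations}, arXiv:1707.08314.
\bibitem{CS2} X. Chen, S. Sun, \emph{Analytic tangent cones of admissible Hermitian-Yang-Mills connections}, arXiv:1806.11247.
\bibitem{CS3} X. Chen, S. Sun, \emph{Algebraic tangent cones of reflexive sheaves}, arXiv:1808.02172.
\bibitem{CS4} X. Chen, S. Sun, \emph{Reflexive sheaves, Hermitian-Yang-Mills connections, and tangent cones}, Invent. Math. 225 (2021); arXiv:1912.09561.
\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{Fef} C. Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. 9 (1983).
\bibitem{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, \emph{Iterated logarithms and gradient flows}, arXiv:1802.04123.
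\bibitem{JSW} A. Jacob, H. S\'a Earp, T. Walpuski, \emph{Tangent cones of Hermitian Yang-Mills connections with isolated singularities}, arXiv:1610.08283.
\bibitem{Lam} S. T. Lam, \emph{Semistability and asymptotics of geometric flows}, arXiv:2606.09235.
\bibitem{Rade} J. R\aa de, \emph{On the Yang-Mills heat equation in two and three dimensions}, J. Reine Angew. Math. 431 (1992).
\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{SZ} S. Sun, J. Zhang, \emph{No semistability at infinity for Calabi-Yau metrics asymptotic to cones}, Invent. Math. 233 (2023).
\bibitem{Tian} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000).
\bibitem{Uh} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).
\bibitem{Wood} C. Woodward, \emph{Localization for the norm-square of the moment map and the two-dimensional Yang-Mills integral}, arXiv:math/0404413.
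\bibitem{Yang} B. Yang, \emph{The uniqueness of tangent cones for Yang-Mills connections with isolated singularities}, arXiv:math/0203077.
\bibitem{Zhang} J. Zhang, \emph{On polynomial convergence to tangent cones for singular K\"ahler-Einstein metrics}, arXiv:2407.07382.
\end{thebibliography}
\end{document}
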